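\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\loc}{_{\mathrm{loc}}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Dt}{\Delta_\tau}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\myproof}{\noindent{\bf Proof.}\quad}
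\newcommand{\myendproof}{\hspace*{\fill}{\bf\small Q.E.D.}\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\title{Almost Sure Relaxation to Ground States in Nonlinear\\
Schr\"odinger Equations with Many Bound States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic Schr\"odinger equation in $\R^3$ with a potential that has
any finite number of bound states. The eigenvalues satisfy the usual
non-resonance and Fermi golden rule conditions, and the resonances with the
continuum may be of any order. We prove that almost every small localized
solution converges to a nonzero nonlinear {\it ground} state plus a free wave.
The remaining data lie in countably many Lipschitz graphs of codimension two.
This establishes the generic relaxation property proposed by Tsai and Yau,
including for excited states that are linearly stable.
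\end{abstract}

\section{Introduction}

Let $\psi:\R\times\R^3\to\C$ solve
\begin{equation}\label{Sch}
i\partial_t\psi=H_0\psi+N(\psi),\qquad \psi(0)=\psi_0,\qquad
H_0=-\Delta+V,\quad N(\psi)=\la|\psi|^2\psi ,
\end{equation}
with $V$ a real Schwartz function and $\la\ne0$ real. Our purpose is to find
which bound state is selected by a typical small solution. The $L^2$ norm and
the energy
$\mathcal H[\psi]=\int\frac12|\nabla\psi|^2+\frac12V|\psi|^2+\frac\la4|\psi|^4$
are conserved, so a solution that starts small in $H^1$ is global and stays
small.

From each simple eigenvalue $e_j$ of $H_0$, with eigenfunction $\phi_j$, there
bifurcates a family of real solutions $Q_j(\rho)=\rho\phi_j+O(\rho^3)$ of
$H_0Q+\la Q^3=EQ$. These are the {\it nonlinear ground states} when $e_j$ is
the lowest eigenvalue $e_0$, and the {\it nonlinear excited states} otherwise.
If $H_0$ has one eigenvalue, all small solutions approach the ground state
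family \cite{GNT}. With two eigenvalues, Tsai and Yau \cite{TY2} found
infinite dimensional families of solutions that converge to excited states.
In \cite{TY1} they asked whether the data of all such solutions have measure
zero, and named this the {\it generic relaxation property}. For two
eigenvalues with $e_0<2e_1$, they proved relaxation to a ground state for data
near an excited state and outside a wedge. In the same setting, \cite{TY3} and
\cite{SW2} show that every small localized solution tends locally to zero, to
a ground state or to an excited state. It is conjectured in \cite{TY3} that
the first and third cases have measure zero. For more eigenvalues, with
resonances of the lowest order, see \cite{T,NPT}.

We take initial data in
\[
Y=H^1(\R^3)\cap L^2_r(\R^3),\qquad L^2_r=\{f:\bk{x}^rf\in L^2\},\qquad r>3/2 .
\]
The space of \cite{TY1} is the case $r>3$. We write $(f,g)=\int f\bar g$,
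$\bk{f,g}=\Re(f,g)$ and $R_+(E)=(H_0-E-i0)^{-1}$. Our assumptions are those of
Cuccagna and Maeda \cite{CM2,CM3}.

\medskip
\noindent{\bf Assumption A0}: Zero is neither an eigenvalue nor a resonance of
$H_0$. The eigenvalues $e_0<\dots<e_n<0$, $n\ge1$, are simple, with real
normalized eigenfunctions $\phi_0,\dots,\phi_n$.

\medskip
\noindent{\bf Assumption A1}: $p\cdot e\neq0$ for all
$p\in\Z^{n+1}\setminus\{0\}$, where $e=(e_0,\dots,e_n)$.

\medskip
\noindent{\bf Assumption A2}: Fermi golden rule. Consider the $p\in\Z^{n+1}$
with $\sum p_k=1$, and put $|p|=(|p_0|,\dots,|p_n|)$. Call $p$ {\it resonant}
if $p\cdot e>0$. Call it {\it minimal} if in addition no resonant $q$ has
$|q|\le|p|$ componentwise with $|q|\ne|p|$. For the unit vectors $\one_k$ let
$u_{\one_k}=\phi_k$, and define recursively
\begin{equation}\label{Gp}
G_p=\la\sum u_{p^1}u_{p^2}u_{p^3},\qquad u_p=-(H_0-p\cdot e)^{-1}G_p .
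\end{equation}
The sum is over $p^1-p^2+p^3=p$ with $|p^1|+|p^2|+|p^3|=|p|$. For minimal $p$,
only non-resonant indices enter $G_p$. We assume that
\[
\Im\,(R_+(p\cdot e)G_p,G_p)>0\qquad\text{for every minimal resonant }p .
\]

There are finitely many conditions in A2, and each of these quantities is
nonnegative in any case. For $n=1$ and $e_0<2e_1$ the only one involves
$G_p=\la\phi_0\phi_1^2$, as in \cite{TY1}. The general classification theorem
is the following \cite{CM1,CM2,CM3}.

\medskip
\noindent{\bf Theorem A} (Cuccagna--Maeda). {\it Assume A0--A2. If
$\norm{\psi_0}_{H^1}$ is small, there are $j\in\{0,\dots,n\}$, $\rho\ge0$ and
$\eta_+\in H^1$ such that}
\begin{equation}\label{asy}
\lim_{t\to\infty}\ \inf_{\theta}\
\norm{\psi(t)-e^{i\theta}Q_j(\rho)-e^{it\Delta}\eta_+}_{H^1}=0 .
\end{equation}

Theorem A does not say which $j$ occurs. Excited states are orbitally unstable
\cite{C,CM1}, but this does not prevent them from attracting a set of positive
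measure. Our result is that they do not attract one.

By a {\it Lipschitz graph of codimension two} we mean a set
$\{f+\Psi(f):f\in\Pi^\perp\}$, where $\Pi\subset H^1$ is a real plane and
$\Psi:\Pi^\perp\to\Pi$ is Lipschitz.

\begin{theorem}\label{main}
Assume A0--A2 and let $r>3/2$. There are $\e_0>0$ and a countable union
$\mathcal N\subset H^1$ of Lipschitz graphs of codimension two with the
following property. If $\psi_0\in Y\setminus\mathcal N$ and
$\norm{\psi_0}_{H^1}<\e_0$, then \eqref{asy} holds with
\[
j=0\qquad\text{and}\qquad\rho>0 .
\]
The set $\mathcal N$ is null for every Borel probability measure on $H^1$ that
is quasi-invariant under the translations in a dense subspace. In particular,
$\mathcal N\cap Y$ is null for every Gaussian measure on $Y$ with full support.
\end{theorem}

The weighted norm of $\psi_0$ need not be small. Its finiteness is used in the
proof, and we make no claim for general $H^1$ data.

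Linear analysis accounts for only a part of the theorem. If $e_0<2e_j$, then
$Q_j$ is exponentially unstable, and an invariant cone argument in the manner
of \cite{BJ} applies. Exponential instability is also the basis of the results
of \cite{JLSX} on excited states of wave equations. If $2e_j<e_0$, then $Q_j$
is linearly stable. Tsai and Yau \cite{TY1} expected generic instability in
this case too, and it occupies most of the paper.

\medskip
\noindent{\bf Slowly damped modes and the loss of one power of $t$}

\smallskip
Near a linearly stable $Q_j$, the amplitudes $z_k$ of the bound states obey
\[
\dot z_k=\big(-i\varpi_k(I)\mp\tfrac12\gamma_k(I)\big)z_k+g_k+\cdots,
\qquad I_k=|z_k|^2 .
\]
Here $g_k$ is the force of the dispersive wave. The modes $k>j$ are damped and
the modes $k<j$ are amplified, at rates $\gamma_k\ge0$ that vanish at $Q_j$.
Convergence to $Q_j$ forces
\begin{equation}\label{heur}
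z_0(T)=-\int_T^\infty
\exp\Big(\int_T^t(i\varpi_0-\tfrac12\gamma_0)\,ds\Big)g_0(t)\,dt+\cdots .
\end{equation}
This looks like two real conditions on the data. However, both sides depend on
the data, and a merely continuous equation can hold on a set of positive
measure. We have to show that the right side is Lipschitz. There may be no
help from $\gamma_0$, which can be integrable in time. The damped modes may
decay like arbitrarily small powers of $t$, each at its own rate. A change of
the data shifts the frequencies, so it multiplies the integrand by at least
$t$. Four ingredients overcome this loss.

\smallskip
1. {\bf A radiating profile.} We construct an approximate solution that
contains the outgoing waves to high order. It combines the refined profile of
\cite{CM2,CM3} with the outgoing resolvent ansatz of \cite{BP,SW1}.

2. {\bf Decay of the remainder.} Although the radiation decays slowly, the
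remainder decays locally like $t^{-3/2}$ in mean square.

3. {\bf The threshold tail.} The rate $t^{-3/2}$ is exactly borderline for
\eqref{heur}. The leading part of the remainder is nearly periodic with the
period of $Q_j$, and a summation by parts gives the missing power.

4. {\bf Sensitivity of the damped modes.} Perturbations of the powers $I_k$
grow more slowly than any power of $t$, however the modes compete. The proof
uses recurrence in the variable $\log t$ and does not need the individual decay
rates. For such rates in Klein--Gordon equations, see \cite{LLY}.

\section{Linearly stable excited states: The set up}

We write $P_c$ and $P_d$ for the continuous and discrete spectral projections
of $H_0$, and
\[
\norm f\loc=\norm{\bk x^{-s_0}f}_{L^4},\qquad
\norm f_+=\norm f_{L^4+L^\infty},\qquad
\norm f_\cap=\norm f_{L^1\cap L^{4/3}} .
\]
The first norm defines $L^4\loc$. Only finitely many derivatives in parameters
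will be used, and $s_0$ is chosen large accordingly.

\subsection{Thin sets}

A subset $B$ of a real Hilbert space is {\it thin} if for every $f\in B$ there
are a plane $\Pi$ and a constant $C$ such that
\begin{equation}\label{thin}
\norm{f'-f}\le C\dist(f'-f,\Pi)\qquad\text{for all $f'\in B$ near $f$.}
\end{equation}

\begin{lemma}\label{l:thin}
A thin subset of $H^1$ lies in countably many Lipschitz graphs of codimension
two. Thinness is preserved by $C^1$ diffeomorphisms. For $B\subset H^1$, it is
enough to have \eqref{thin} in the $L^2$ norm, with $\Pi\subset L^2$.
\end{lemma}

\myproof
The inequality survives small changes of $\Pi$, so $\Pi$ can be taken from a
countable dense family of planes in $H^1$. Split $B$ into countably many sets
on which \eqref{thin} holds for all pairs, with the same $\Pi$ and $C$. Each is
a Lipschitz graph over a subset of $\Pi^\perp$, and Lipschitz maps into a plane
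extend. For a diffeomorphism, transport $\Pi$ by the derivative at $f$.
Finally, let $h=f'-f$ and $\pi\in\Pi\subset H^1$. The $L^2$ inequality gives
$\norm\pi_{H^1}\les\norm\pi_{L^2}\les\norm{h-\pi}_{L^2}$, hence
$\norm h_{H^1}\les\norm{h-\pi}_{H^1}$.
\myendproof

The time $T$ map of \eqref{Sch} is a smooth diffeomorphism of a small ball of
$H^1$ onto its image. Thus thinness may be checked at any fixed time.

\subsection{The radiating profile}

Until the end of \S4, we fix $j\ge1$ with $2e_j<e_0$. Put
\[
\mu=-e_j,\qquad \omega_k=|e_k-e_j|,\qquad s_k=\mathop{\rm sgn}(k-j).
\]
Then $\omega_k<\mu$ for every $k$. The modes $k<j$ are called {\it lower} and
the modes $k>j$ {\it upper}. For $z\in\C^{n+1}$ let $I_k=|z_k|^2$ and
$\zeta=(z_k)_{k\ne j}$. Let $z^p$ be the product of the $z_k^{p_k}$ for
$p_k\ge0$ and the $\bar z_k^{\,-p_k}$ for $p_k<0$. A function $z^pf(I)$ is a
{\it harmonic} of type $p$.

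Let $\RR$ be the set of minimal elements of
$\{m\in\N^{n+1}:m\cdot\omega>\mu\}$. It is finite and contains a multiple of
each $\one_k$, $k\ne j$. Its elements have $m_j=0$ and $\sum m_k\ge2$. Since
$p\cdot e=-\mu+\sum s_kp_k\omega_k$, a resonant $p$ has $|p|\cdot\omega>\mu$.
For $m\in\RR$ there is exactly one resonant $p=p(m)$ with $|p_k|=m_k$ for all
$k\ne j$. It has $p_k=s_km_k$ for $k\neq j$, and it is minimal. Define
\[
R^2=\sum_{m\in\RR}I^m,\qquad
\sigma_k^2=\sum_{m\in\RR,\ m_k>0}I^{m-\one_k}.
\]

The {\it weight} of a monomial $z^a\bar z^b$ is $(a+b)\cdot\omega$. Among smooth
functions of $z$, let $\mm$ be the ideal generated by the monomials of weight
$>\mu$. Let $\mm_k$ be generated by those of weight $>\mu-\omega_k$. We use the
same notation for vector valued functions. Derivatives in $z_k,\bar z_k$ map
$\mm$ to $\mm_k$. Elements of $\mm$ are $O(R)$ and elements of $\mm_k$ are
$O(\sigma_k+R)$.

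An {\it outgoing} function is a finite sum $f_0+\sum R_+(E_i)^{l_i}f_i$, where
$E_i>0$ and the Schwartz functions $f_i$ depend smoothly on the parameters.
Here $R_+^l=\partial_E^{l-1}R_+/(l-1)!$. It is smooth in $x$ and polynomially
bounded with its derivatives. Its size means the size of the $f_i$.

\begin{proposition}\label{p:prof}
Near $z=0$ there are a finite sum of harmonics
$U=\sum z^pU_p(I)=\sum z_k\phi_k+O(|z|^3)$, with $\sum p_k=1$, and a vector field
$X$ with components $X_k=\chi_k(I)z_k$, $\chi_k(0)=-ie_k$, with the following
properties. Write $U=\Phi+Z$, where $Z$ consists of the resonant harmonics.
Then $\Phi$ is Schwartz and $Z\in\mm$ is outgoing. On $\zeta=0$, $U$
parametrizes the states $e^{i\theta}Q_j$. There is $N_d\in\mm^3$, with values
in the range of $P_d$, such that for all $y\in\C^{n+1}$
\begin{equation}\label{prof}
\mathcal E:=H_0U+N(U)-N(Z)+N_d-iXU\in\mm^4,\qquad
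\bk{N(Z)-N_d,\,D\Phi\,y}\in\mm^4 .
\end{equation}
Moreover, with smooth real $\Gamma_p$,
\begin{equation}\label{rate}
XI_k=-\sum_{p\text{ resonant}}p_k\,\Gamma_p(I)\,I^{|p|},\qquad
\Gamma_{p(m)}(0)>0\quad(m\in\RR).
\end{equation}
\end{proposition}

\myproof
Fix $M$ so large that monomials in $\zeta,\bar\zeta$ of degree $M$ lie in
$\mm^4$. We first find $U$, $X$, $N_d$ as polynomials in $\zeta,\bar\zeta$,
with coefficients smooth in $z_j$, so that both expressions in \eqref{prof}
vanish through degree $M$.

In degree zero, take the bound state $Q=Q(z_j)$ and its frequency
$\varpi_j(I_j)$. In degree one, the harmonics $\one_k$ and $2\one_j-\one_k$
satisfy a real eigenvalue problem for a frequency $\varpi_k(I_j)$. The
eigenvalue $e_k$ is simple, and $2e_j-e_k$ is negative and not an eigenvalue.
So the implicit function theorem gives a real solution issuing from
$(\phi_k,e_k)$.

Now let $\pi$ be a monomial in $\zeta,\bar\zeta$ of degree at least two, and
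suppose that the lower degrees are known. Since $N(Z)=O(|\zeta|^6)$ and
$D\Phi(0)y=\sum y_k\phi_k$, the second condition in \eqref{prof} determines
$N_d$ in this degree from known terms. It also gives $N_d\in\mm^3$. Let $A$ and
$A^*$ be the coefficients of $\pi$ and $\bar\pi$ in $U$. They belong to
harmonics $p$ and $p^*=2\one_j-p$, and we need
\[
(H_0-p\cdot\varpi)A+\la\,(2|Q|^2A+Q^2\overline{A^*})=f ,
\]
together with the analogous equation for $A^*$. The known term $f$ comes from
$N(U)-N(Z)+N_d$, which is Schwartz, and from $X$ acting on earlier terms of the
same harmonic. So $f$ is Schwartz if $p$ is non-resonant, and outgoing at
energy $p\cdot\varpi$ if $p$ is resonant.

If $p$ is not a unit vector, $p\cdot e$ is neither zero nor an eigenvalue, by
A1. We then invert $H_0-p\cdot\varpi$ by $R_+(p\cdot\varpi)$. If $p=\one_k$, a
coefficient of $X_k$ is an extra unknown. At $z_j=0$ it enters as a multiple of
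$\phi_k$, and we impose $(A,\phi_k)=0$. In all cases the system is uniquely
solvable at $z_j=0$, and the coupling is small and localized. A Neumann series
solves it for small $z_j$.

To obtain \eqref{rate}, let $f^{[p]}$ denote the harmonic of type $p$ of $f$,
and put
\[
J_k=\sum_{p\text{ non-resonant}}p_k\norm{U^{[p]}}_{L^2}^2=I_k\,(1+O(|I|)).
\]
Let $\partial_k$ be the derivative in $\arg z_k$, and let ``av'' be the average
over all the arguments. Modulo $O(|\zeta|^{M+1})$, \eqref{prof} gives
\begin{align*}
XJ_k&=2\,{\rm av}\bk{N(U),\partial_k\Phi}
=-2\,{\rm av}\bk{N(U)-N(Z),\partial_kZ}\\
&=-2\sum_{p\text{ resonant}}p_k\Im\big((N(U)-N(Z))^{[p]},U^{[p]}\big).
\end{align*}
The second equality holds because $\bk{N(U),\partial_kU}-\bk{N(Z),\partial_kZ}$,
taken as one integral, is the $\partial_k$ derivative of the convergent
integral $\frac\la4\int(|U|^4-|Z|^4)$. The last sum has the form of the right
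side of \eqref{rate}. For $p=p(m)$, the Taylor coefficients at $z=0$ of the
$z^q$ with $|q|\le|p|$ obey \eqref{Gp}. The terms $N(Z)$ and $N_d$ do not
contribute, since these monomials have weight less than $2\mu$. Hence
$U_p(0)=-R_+(p\cdot e)G_p$ and $\Gamma_p(0)=2\Im(R_+(p\cdot e)G_p,G_p)>0$.

Finally use $z_k\sqrt{J_k/I_k}$ as new coordinates, so that $J=I$. The error in
\eqref{rate} is a function of $I$ divisible by $I_k$. We remove it by changing
$X_k$ by $O(|\zeta|^M)$, which preserves \eqref{prof}.
\myendproof

\subsection{Equations}

Let $\mathcal L=H_0+N'(U)$, which is symmetric for $\bk{\cdot,\cdot}$. For
$f=U,\Phi,Z$, put $B^f=iD(Xf)-\mathcal L\,Df$. Differentiating \eqref{prof}
shows that $B^U\in\mm$. The function $B^\Phi=B^U-B^Z$ is Schwartz, and its
$z_k,\bar z_k$ components lie in $\mm_k$ because $Z,XZ\in\mm$. Define
\[
\M(y',y)=\bk{iDU\,y',D\Phi\,y}.
\]
We regard $\M$ as a matrix in the coordinates $z_k,\bar z_k$, with rows
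corresponding to $y$. It is invertible for small $z$. The next lemma keeps a
weakly damped mode from feeling the force on a strongly damped one.

\begin{lemma}\label{l:M}
If the $k$-th entries of a vector $b$ lie in $\mm_k$ for every $k$, the same is
true of $\M^{-1}b$.
\end{lemma}

\myproof
Let $\mathfrak A$ be the set of matrices whose $(k,l)$ block lies in the ideal
generated by the monomials of weight $\ge\omega_l-\omega_k$. This algebra
preserves the stated class of vectors. By the Cayley--Hamilton theorem it
contains the inverses of its invertible elements. So we need
$\M\in\mathfrak A$.

A matrix function that is covariant under separate rotations of the $z_k$ lies
in $\mathfrak A$, since its off-diagonal $(k,l)$ entries contain $z_l$ or
$\bar z_l$. This applies to $DX$, to its transpose, and to the average of the
bilinear form $\M$ over these rotations. The symmetry of $\mathcal L$ gives,
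for the Lie derivative $L_X\M=X\M+\M\,DX+DX^T\M$,
\[
(L_X\M)(y',y)=\bk{B^Uy',D\Phi\,y}-\bk{DU\,y',B^\Phi y}.
\]
Its $k$-th rows lie in $\mm_k$. Since $\omega_l<\mu$, we get
$L_X\M\in\mathfrak A$.

Split the form $\M$ into its finitely many Fourier components $\M^q$ under the
rotations. Each $L_X\M^q$ lies in $\mathfrak A$. Every entry of $\M^q$ is a
single harmonic, and $XI_k\in\mm$. So, modulo $\mm$, $X$ acts on each entry by
multiplication. Hence $L_X\M^q=\mathcal T(z)\M^q$ modulo $\mm$, where
$\mathcal T(z)$ is a linear map on matrices which preserves $\mathfrak A$, and
$\mathcal T(0)=-i\,q\cdot e$. For $q\ne0$ it is invertible by A1, and its
inverse also preserves $\mathfrak A$. Thus $\M^q\in\mathfrak A$.
\myendproof

By the implicit function theorem, each $\psi$ that is small in $L^4$ has a
unique decomposition
\begin{equation}\label{dec}
\psi=U(z)+h=\Phi(z)+\eta,\qquad \bk{ih,D\Phi(z)y}=0\quad\text{for all }y,
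\end{equation}
with $z$ small. The map $\psi\mapsto(z,P_c\eta)$ is a diffeomorphism of a small
ball of $H^1$ onto an open subset of $\C^{n+1}\times P_cH^1$. The function $h$
need not decay in $x$ and is measured only in $L^4\loc$. Put $v=P_ch$. The
constraint determines $P_dh$ as a linear function of $v$, of norm $O(|z|^2)$.

For a solution of \eqref{Sch}, write $\dot z=X+g$ and
$N_2=N(U+h)-N(U)-N'(U)h$. Then
\[
i\partial_th=\mathcal Lh+N_2+N(Z)-N_d+\mathcal E-iDU\,g .
\]
Differentiating the constraint in \eqref{dec} and using the definition of
$B^\Phi$, we find
\[
\M(g,y)-\bk{ih,D^2\Phi(g,y)}
=-\bk{h,B^\Phi y}+\bk{N_2+N(Z)-N_d+\mathcal E,\,D\Phi\,y}.
\]
We solve this for $g$ with Lemma \ref{l:M} and \eqref{prof}. We also note that
\[
N(U+h)-N(U)+N(Z)=N(\eta)+[N(\Phi+\eta)-N(\eta)]-[N(\Phi+Z)-N(Z)],
\]
where every term in the brackets has a factor $\Phi$. The result is the system
\begin{align}
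\dot z_k&=\chi_k(I)z_k+g_k,\qquad
g_k=b_k(z)v+g_k^{(0)}(z)+g_k^{(2)}(z,v),\label{z.eq}\\
i\partial_t\eta&=H_0\eta+N(\eta)+\mathcal G(z,v),\label{eta.eq}\\
i\partial_tv&=H_0v+P_c\big[N(\eta)+W(z_j)v+\mathcal K(z,v)\big].\label{v.eq}
\end{align}
Here $\mathcal G=N(\Phi+\eta)-N(\eta)+H_0\Phi-iX\Phi-iD\Phi\,g$. All the maps
are smooth for small $(z,v)\in\C^{n+1}\times L^4\loc$, and they have the
following structure.

\begin{enumerate}
\item $b_k\in\mm_k$ is a real linear functional of $v$, $g_k^{(0)}\in\mm^4$, and
$g_k^{(2)}$ vanishes to second order at $v=0$.
\item $\mathcal G$ and $P_d\eta$ take values in $L^2_3$ and lie in $\mm$ when
$v=0$.
\item $W:L^4\loc\to L^2_3$ is real linear, and $\mathcal K$ is the sum of an
$L^2_3$ function and an outgoing one. We have $\mathcal K(z,0)\in\mm^3$, and
$D_v\mathcal K=0$ when $\zeta=0$ and $v=0$.
\item The $v$ derivatives of $\mathcal G$, $P_d\eta$, $Wv$ and $\mathcal K$
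vanish at $(0,0)$. They are therefore $O(\e_0)$.
\end{enumerate}

\subsection{Linear estimates}

Under A0 we have
$\norm{e^{-itH_0}P_cf}_{L^q}\les|t|^{-3(1/2-1/q)}\norm f_{L^{q'}}$ for
$2\le q\le\infty$ \cite{JSS}. The Strichartz estimates follow, including the
endpoint $L^2_tL^6_x$ \cite{KT}. For $0<a<1$, Galtbayar and Yajima \cite{GY}
prove that there is a finite rank operator $P$ with
\[
\norm{\bk x^{-a}(e^{-itH_0}P_c-t^{-3/2}P)f}_{L^\infty}
\les t^{-(3+a)/2}\norm{\bk x^af}_{L^1}.
\]
Consequently, for bounded $\tau\ge0$ and $t\ge1$,
\begin{equation}\label{GY}
\norm{(e^{-i\tau H_0}-1)e^{-itH_0}P_cf}\loc
\les t^{-(3+a)/2}\norm{\bk x^af}_{L^1}.
\end{equation}

In these local estimates, outgoing functions behave like Schwartz functions
for $t\ge0$. Indeed, take $\varphi\in C_c^\infty(0,\infty)$ equal to $1$ near
$E$. The function $\tilde f=(1-\varphi(H_0))(H_0-E)^{-l}f$ is Schwartz, and
\begin{equation}\label{out}
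e^{-itH_0}\big(R_+(E)^lf-\tilde f\big)
=\frac{i^l}{(l-1)!}\int_0^\infty s^{l-1}e^{iEs}e^{-i(t+s)H_0}\varphi(H_0)f\,ds .
\end{equation}
The right side is $O(\bk t^{-3})$ in $L^4\loc$, because
$\norm{e^{-itH_0}\varphi(H_0)f}\loc$ decays like any prescribed power of $t$
when $s_0$ is large \cite{JMP}.

Put $\D F(t)=\int^t e^{-i(t-s)H_0}P_cF(s)\,ds$, the lower limit being the
initial time. Let $\kk(t)=\min(t^{-3/4},t^{-3/2})$ for $t>0$. Then
$\norm{\D F}_+\les\kk*\norm F_\cap$.

\begin{lemma}\label{l:D}
{\rm(a)} If $f\ge0$ is locally bounded and $f\le f_0+\theta\,\kk*f$ with
$\theta$ small, then $f\les f_0+\kk*f_0$. For $0\le b\le1$, convolution with
$\kk$ preserves each of the bounds $f(t)\les\bk t^{-b}$ and
$\norm f_{L^2(t,\infty)}\les\bk t^{-b}$.

{\rm(b)} The part of $\D F(t)$ with $s\in J=[t-2L,t-L]$ has $L^4$ norm at most
\[
CL^{-3/4}\norm S_{L^2(J)}^{1/2}\norm S_{L^1(J)}^{1/2}
\le CL^{-1/2}\norm S_{L^2(J)},\qquad S=\norm F_\cap .
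\]

{\rm(c)} For $1\le q<4/3$,
$\norm{\D F}_{L^2_tL^4\loc}\les\norm F_{L^2_t(L^q\cap L^{4/3})}$.
\end{lemma}

\myproof
For (a), iterate using $\kk*\kk\les\kk$, and split convolutions at $t/2$.
For (b), the $L^2$ norm is $\les\norm S_{L^2(J)}$ by the dual endpoint estimate,
and the $L^\infty$ norm is $\les L^{-3/2}\norm S_{L^1(J)}$.

For (c), the part $t-s\le1$ is bounded by the $L^{4/3}\to L^4$ estimate.
Consider the part $L\le t-s\le2L$. It maps $L^2_tL^1_x$ to $L^2_tL^\infty_x$
with norm $\les L^{-1/2}$. It maps $L^2_tL^2_x$ to $L^2_tL^6_x$ with norm
$\les L^{1/2}$. To see this, cut $F$ into time intervals of length $L$ and apply
the Minkowski and endpoint inequalities to each piece; the images have bounded
overlap in time. Interpolation gives the norm $L^{3/2-2/q}$ on $L^2_tL^q_x$,
which is summable over dyadic $L\geq1$.
\myendproof

\section{Linearly stable excited states: The estimates}

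In this section $\psi_0\in Y$, $\norm{\psi_0}_{H^1}<\e_0$, and \eqref{asy}
holds with our fixed $j$ and some $\rho>0$. Then $\zeta\to0$, $I$ tends to a
positive multiple $I_\infty$ of $\one_j$, and $\norm\eta_{L^q}\to0$ for
$2<q\le4$. Constants may depend on the solution, except those that multiply
$\e_0$ in terms to be absorbed. The function $v$ is always measured in
$L^4\loc$. Put
\[
\e=\norm v\loc+R^3,\qquad \tau=2\pi/|\chi_j(I_\infty)|,\qquad
\Dt f(t)=f(t+\tau)-f(t).
\]
All the $\chi_k(I_\infty)$ are purely imaginary, and $\tau$ is the period of the
limiting bound state.

\begin{proposition}\label{p:decay}
There are $0<\beta\le c\le1/16$, depending only on $V$ and $r$, such that for
$t\ge1$
\begin{gather}
|I-I_\infty|\les t^{-4c},\qquad R\les t^{-1/2-2c},\qquad
\norm\eta_{L^4}+\e\les t^{-1/2-c},\label{d1}\\
\norm\e_{L^2(t,\infty)}\les t^{-1},\label{d2}\\
\norm{\Dt v}_{L^2(t,\infty)}\les t^{-1-\beta},\qquad
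|z_k|\les t^{-1-\beta}\quad(k<j).\label{d3}
\end{gather}
\end{proposition}

The proof takes up the next two subsections. We first record what
\eqref{rate} says near $I_\infty$. Let
\[
\gamma_k(I)=\sum_{m\in\RR}a_mm_kI^{m-\one_k},\qquad
a_m=\Gamma_{p(m)}(I_\infty)\,|I_\infty|^{|p(m)_j|}>0 .
\]
Thus $\gamma_k$ is comparable to $\sigma_k^2$. If a resonant $p$ is not one of
the $p(m)$, then $(|p_l|)_{l\ne j}$ strictly dominates some $m\in\RR$. For
$p_k\neq0$, the term $I^{|p|-\one_k}$ is then $O(|\zeta|^2\sigma_k^2)$ if
$m_k>0$, and $O(R^2)$ if $m_k=0$. Hence
\begin{equation}\label{chi}
2\Re\chi_k=-s_k\gamma_k\,(1+O(|I-I_\infty|))+O(R^2),\qquad
|g_k|\les(\sigma_k+R+\e)\,\e .
\end{equation}
For large $t$ it follows that, with some $c_1>0$,
\begin{equation}\label{Iineq}
s_k\dot I_k\le-c_1\sigma_k^2I_k+CR^2I_k+C\e^2\quad(k\ne j),\qquad
|\dot I|\les R^2+\e^2 .
\end{equation}

\subsection{Estimates of the dispersive part}

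We have $\norm v\loc\les\norm\eta_++R$ and
$\norm{N(\eta)}_\cap\les\e_0^2\norm\eta_+$. So \eqref{eta.eq}, \eqref{v.eq} and
Lemma \ref{l:D}(a) give
\begin{gather}
\norm\eta_++\norm{N(\eta)+\mathcal G}_\cap\les S:=\bk t^{-3/2}+R+\kk*R,
\label{S}\\
\e\les f_0+\kk*f_0,\qquad f_0=\bk t^{-3/2}+R^3+\norm{\D N(\eta)}\loc .
\label{eps}
\end{gather}

\step{Step 1.} A first rate of decay.

By H\"older's inequality,
$\norm{N(\eta)}_{L^{8/7}\cap L^{4/3}}\les
\norm\eta_{L^{16/7}\cap L^4}^2\norm\eta_+=o(1)S$. We estimate $\D N(\eta)$ with
the integrable kernel $\min(t^{-3/4},t^{-9/8})$. Splitting the convolutions at
$t/2$ and $t/4$, we obtain for $t'>t$
\begin{equation}\label{crude}
\norm\e_{L^2(t,t')}\le o(1)\norm R_{L^2(t/4,t')}
+Ct^{-5/8}\Big(1+\int_0^tR\,ds\Big),
\end{equation}
where $o(1)\to0$ as $t\to\infty$. Summing \eqref{Iineq} over $k\ne j$ gives
\[
\norm R^2_{L^2(t,t')}\les|\zeta(t)|^2+|\zeta(t')|^2+\norm\e^2_{L^2(t,t')}.
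\]
Hence $R,\e\in L^2$. The functions $\Theta(t)=\int_t^\infty R^2$ and
$\mathcal V(t)=\int_t^\infty\e^2$ therefore satisfy
\[
\Theta(t)\les|\zeta(t)|^2+\mathcal V(t),\qquad
\mathcal V(t)\le o(1)\,\Theta(t/4)+Ct^{-1/4}.
\]
Let $n_0\ge4$ bound the degrees of the $m\in\RR$, so that
$|\zeta|^{2n_0}\les R^2$. At some point of $[t/2,t]$ we have $R^2\les1/t$. Thus
$\Theta(t)\le Ct^{-1/n_0}+o(1)\Theta(t/8)$. With $c=1/(4n_0)$, this and
\eqref{Iineq} yield
\begin{equation}\label{first}
\Theta+\mathcal V+|I-I_\infty|\les t^{-4c},\qquad
\norm S_{L^2(t,\infty)}\les t^{-2c}.
\end{equation}

\step{Step 2.} A pointwise bound for $R$.

If $m\in\RR$ involves only upper modes, \eqref{Iineq} gives
$\frac d{dt}I^m\les R^2I^m+|\zeta|^2\e^2$. We integrate from a time in
$[t/2,t]$ and average over that time. For a lower mode, we integrate
\eqref{Iineq} from infinity and get $I_k\les\mathcal V$. If $m$ involves this
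mode, then $I^m\le|\zeta|^2I_k$. Together,
\begin{equation}\label{Rsup}
R(t)^2\les t^{-4c}\big(t^{-1}+\mathcal V(t/2)\big),\qquad
I_k\les\mathcal V\quad(k<j).
\end{equation}

\step{Step 3.} Improving the rate.

Suppose that $\mathcal V^{1/2}\les t^{-b}$ with $0<b\le1/2$. Then
$R\le S\les t^{-b-2c}$. We apply Lemma \ref{l:D}(b) to \eqref{eta.eq}. Since
$\int_0^tS\les t^{1/2-2c}$, the part $t-s\gtrsim t$ of the Duhamel integral is
$O(t^{-1/2-c})$ in $L^4$. So is the free term. Summing over dyadic $L$,
\[
\norm{\eta(t)}_{L^4}\les t^{-1/2-c}+S(t)+\int_0^1s^{-3/4}S(t-s)\,ds
+\sum_{1\le L\le t/4}L^{-1/2}\norm S_{L^2(t-2L,t-L)} .
\]
There are $O(\log t)$ terms, so
\begin{equation}\label{L4}
\norm{\eta(t)}_{L^4}\les t^{-b-c},\qquad
\norm\eta_{L^2(T,\infty;L^4)}\les T^{-c}.
\end{equation}
We have $\norm{N(\eta)}_{L^{4/3}}\les\norm\eta_{L^4}^3$ and
$\norm{N(\eta)}_{L^1}\les\norm\eta_{L^4}^2$. Their $L^2(T,\infty)$ norms are
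$O(T^{-2b-3c})$ and $O(T^{-b-2c})$. Let $\mathcal X=L^q\cap L^{4/3}$ with
$1/q=(3+c)/4$. Interpolation and \eqref{L4} give
\begin{equation}\label{Nb}
\norm{N(\eta)}_{L^2(T,\infty;\mathcal X)}\les T^{-2b-2c},\qquad
\int_T^\infty\norm{N(\eta)}_{L^1}\,ds\les T^{-2c}.
\end{equation}
For $t\ge T$, the sources at times $s<T/2$ contribute $O(t^{-3/2})$ to
$\D N(\eta)$. Lemma \ref{l:D}(c) applies to the others. Now \eqref{eps} gives
$\mathcal V^{1/2}\les t^{-2b}$.

Starting from \eqref{first}, we may take $b=1/2$ after finitely many steps.
This proves \eqref{d1} and \eqref{d2}. It also gives \eqref{Nb} with $b=1/2$,
and $|z_k|\les t^{-1}$ for $k<j$.

\subsection{The threshold tail and the lower modes}

By \eqref{z.eq}, \eqref{d1} and the choice of $\tau$, we have
$|\Dt z|\les t^{-2c}$. Choose $0<a<1$ with $\bk x^a\psi_0\in L^1$, and put
$\beta=ca/4$. For $t\ge T$, split the Duhamel formula for \eqref{v.eq} at
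$s=T/2$.

To the early part we apply \eqref{GY} and \eqref{out}. The sources $Wv$ and
$\mathcal K$ are integrable in time by \eqref{d2}. So they and the initial data
contribute $O(t^{-(3+a)/2})$ to $\Dt v$. Since
$\norm{\bk x\psi(s)}_{L^2}\les\bk s$, we have
$\norm{\bk xN(\eta(s))}_{L^1}\les\bk s$. Hence the part $s\le T^{a/8}$ of the
source $N(\eta)$ contributes $O(t^{-3/2}T^{-a/4})$. By \eqref{Nb}, the rest of
its early part contributes $O(t^{-3/2}T^{-\beta})$.

In the late part, $\mathcal K$ has size $O(R^3+t^{-2c}\e)$. So $\mathcal K$ and
$N(\eta)$ contribute $O(T^{-1-2c})$ in $L^2(T,\infty)$, even before $\Dt$ is
applied. For $Wv$ we use the identity, valid for any initial time $t_0$,
\begin{equation}\label{comm}
\Dt\D F(t)=\D(\Dt F)(t)+\int_{t_0}^{t_0+\tau}e^{-i(t+\tau-s)H_0}P_cF(s)\,ds .
\end{equation}
With $t_0=T/2$ and $F=Wv$, the last integral is $O(t^{-3/2}T^{-1})$. Also
$\Dt(Wv)=W\Dt v+O(t^{-2c}\e(t+\tau))$. Therefore
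\[
\norm{\Dt v}_{L^2(T,\infty)}\le C\e_0\norm{\Dt v}_{L^2(T/2,\infty)}
+C'T^{-1-\beta},
\]
and the first bound in \eqref{d3} follows.

By \eqref{chi} and \eqref{d1}, for $1\le s\le t$,
\begin{equation}\label{prop}
\Big|\exp\Big(\pm\int_s^t\chi_k\Big)\Big|\les
\exp\Big(-c_1\int_s^t\sigma_k^2\Big),\qquad
\text{with $+$ for $k\ge j$ and $-$ for $k<j$.}
\end{equation}
In particular, the product of this factor with $\sigma_k$ has bounded $L^2$ norm
in either time variable.

Fix $k<j$ and write $b_k=\sum\pi(\zeta)\ell_\pi(z)$, with $\ell_\pi$ smooth.
Here $\pi$ runs over the monomials with $|\pi|^2=I^{m-\one_k}$ or $|\pi|^2=I^m$,
$m\in\RR$. We call $\pi$ {\it principal} if it is of the first kind and
$\pi\bar z_k$ is not a function of $I$. Any other $\pi$ is bounded by $R$ or
contains $z_k$, so it is $O(t^{-1/2-2c})$.

\begin{lemma}\label{l:osc}
For principal $\pi$, any scalar function $q$, and $1\le t\le t_1\le\infty$,
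\[
\Big|\int_t^{t_1}e^{-\int_t^s\chi_k}\,\pi(\zeta(s))\,q(s)\,ds\Big|
\les\norm{\Dt q}_{L^2(t,t_1-\tau)}+\norm{s^{-2c}q}_{L^2(t,t_1)} .
\]
\end{lemma}

\myproof
Let $E(s)=e^{-\int_t^s\chi_k}\pi(\zeta(s))$. Then $\norm E_{L^2}\les1$ and
$|E|\les s^{-2c}$. By \eqref{z.eq}, $\dot E=(i\vartheta+O(s^{-4c}))E+O(\e)$.
Here $\vartheta=p\cdot e+O(\e_0^2)$ is a real constant, and $p$ belongs to a
finite set of nonzero integer vectors with $p_j=0$. Since
$\tau=2\pi/\mu+O(\e_0^2)$, A1 shows that $|e^{i\vartheta\tau}-1|\gtrsim1$.
We have $E(s+\tau)=e^{i\vartheta\tau}E(s)+E_1(s)$ with
$\norm{s^{2c}E_1}_{L^2}\les1$. Hence
\[
\int_{t+\tau}^{t_1}Eq-e^{i\vartheta\tau}\int_t^{t_1-\tau}Eq
=\int_t^{t_1-\tau}\big(E(s+\tau)\Dt q+E_1q\big)\,ds .
\]
Each integral on the left differs from $\int_t^{t_1}Eq$ by an integral over an
interval of length $\tau$. The Schwarz inequality finishes the proof.
\myendproof

Since $z_k\to0$, we have $z_k(t)=-\int_t^\infty e^{-\int_t^s\chi_k}g_k\,ds$.
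Apply Lemma \ref{l:osc} with $q=\ell_\pi(z)v$ to the principal terms. They
contribute $O(t^{-1-\beta})$. The other terms of $g_k$ are
$O((s^{-1/2-2c}+\e)\e)$ and contribute $O(t^{-1-2c})$. This completes the proof
of Proposition \ref{p:decay}.

\subsection{The linearized rate equations}

In this subsection $I$ denotes only the vector of upper modes. Sums over $m$
are restricted to the $m\in\RR$ that involve only upper modes. Put
\[
\gamma_k^+=\sum_ma_mm_kI^{m-\one_k},\qquad
\mathsf A_{kl}=\partial_{I_l}(\gamma_k^+I_k)=\sum_ma_mm_km_lI^{m-\one_l}.
\]
By \eqref{chi} and Proposition \ref{p:decay},
\begin{equation}\label{approx}
\dot I_k=-\big[(1+o(1))\gamma_k^++o(1/t)\big]I_k+n_k,\qquad
\int_t^\infty|n_k|\,ds=o(1/t),\qquad 0\le I_k\le1 .
\end{equation}

\begin{lemma}\label{l:sens}
Let $I$ satisfy \eqref{approx} and let $\kappa>0$. Every solution of
$\dot y=-\mathsf A(I(t))y+f$ satisfies, for $1\le t_0\le t$,
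\[
|y(t)|+\int_{t_0}^t\sum_l\gamma_l^+|y_l|\,ds
\le C_\kappa\,t^\kappa\Big(|y(t_0)|+\int_{t_0}^t|f|\,ds\Big).
\]
\end{lemma}

\myproof
By superposition we may take $f=0$. For fixed $L$ and $t\le t'\le e^Lt$,
\eqref{approx} shows that every monomial is almost decreasing:
\begin{equation}\label{mono}
I^a(t')\le(1+o(1))I^a(t)+o(1/t).
\end{equation}
Also, if $I^a\gtrsim1/t$ on such an interval, then so is each of its factors
$I_l$. The term $n_l$ then changes $\log I_l$ by only $o(1)$.

\step{Step 1.} A bound on each interval $[T,eT]$.

For $m\ge\one_k+\one_l$, where $k=l$ is allowed, let
$u=\min(I^{m-\one_k},I^{m-\one_l})$. We claim that $u(T)\le C_1/T$ for large
$T$. If $u(T)\ge1/T$, then $u\gtrsim1/T$ on $[T/2,T]$ by \eqref{mono}. The first
monomial contains $I_l$, the second contains $I_k$, and
$\gamma_k^+,\gamma_l^+\gtrsim u$. So $\frac d{dt}\log u\le-c_1u$ on this
interval, up to a term whose $L^1$ norm is $o(1)$. The claim follows.

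Call $(m,l)$ {\it large} if $m_l>0$ and $I^{m-\one_l}(T)>C_1/T$. By the claim,
$m_l=1$ and $I_l(T)<I_k(T)$ for every other $k$ with $m_k>0$. Put
$\varphi_l=(2n_0)^{\#\{k:\,I_k(T)>I_l(T)\}}$. For a large pair,
$\sum_{k\ne l}m_k\varphi_k\le\varphi_l/2$. For the other pairs,
$I^{m-\one_l}\les1/T$ on $[T,e^LT]$. Hence on this interval, for any set
$\mathcal S$ of modes and for $T$ large depending on $L$,
\begin{equation}\label{l1}
\frac d{dt}\sum_{k\in\mathcal S}\varphi_k|y_k|\le
\sum_{l\in\mathcal S}\Big(\frac CT-c_1\gamma_l^+\Big)|y_l|
+C\sum_{k\in\mathcal S,\ l\notin\mathcal S}\mathsf A_{kl}|y_l| .
\end{equation}
Taking all modes and $L=1$, we get
\begin{equation}\label{unit}
\sup_{[T,eT]}|y|+\int_T^{eT}\sum_l\gamma_l^+|y_l|\,dt\le C|y(T)| .
\end{equation}
It remains to prove $|y(t)|\le C_\kappa t^\kappa|y(t_0)|$. The bound on the
integral then follows by summing \eqref{unit}.

\step{Step 2.} Recurrent limits are constant.

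Let $s=\log t$ and $w_{mk}(s)=tI^{m-\one_k}$ for $m_k>0$. Put
$\alpha_k=t\gamma_k^+=\sum a_mm_kw_{mk}$. Regard $w$ as a family of functions
$\R\to[0,\infty]$, constant for $s<0$, with the topology of local convergence in
measure. By \eqref{mono} and Helly's theorem, its forward translates are
precompact. In any limit of translates to $+\infty$, each $e^{-s}w_{mk}$ is
nonincreasing. The convergence is locally uniform where the limit is continuous.

Let $w$ now be such a limit which is recurrent in both time directions. We
claim that it is constant. By monotonicity and recurrence, each $w_{mk}$ is
identically $0$, identically $\infty$, or finite and positive. In the last case
$\log w_{mk}$ is locally bounded along the approximating sequence. By
\eqref{approx}, $\alpha_l$ is then finite for every $l$ occurring in
$m-\one_k$, and
\begin{equation}\label{logw}
\frac d{ds}\log w_{mk}=1-(m-\one_k)\cdot\alpha .
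\end{equation}
Draw an arrow $k\to l$ for each such $l$, allowing loops. We use induction on
the strongly connected components $\mathcal C$ of this graph. Thus we assume
that $\alpha_l$ is constant at the heads of all arrows leaving $\mathcal C$.
If $\mathcal C$ has no cycle, the right side of \eqref{logw} is constant, and by
recurrence it is zero.

Suppose that $\mathcal C$ has a cycle. Then all $w_{mk}$ with $k\in\mathcal C$
are finite. Along an arrow, $I_k/I_l=w_{ml}/w_{mk}$ has a finite limit. Going
around cycles, we see that all ratios within $\mathcal C$ have positive finite
limits. After a common normalization, the $I_k$ with $k\in\mathcal C$ therefore
converge to positive functions $J_k$, and
\[
J_k'=-\alpha_kJ_k,\qquad w_{mk}=b_me^{\theta_ms}J^{\bar m}/J_k .
\]
Here $\bar m$ is the restriction of $m$ to $\mathcal C$, and $b_m\ge0$ and
$\theta_m$ are constants. Let $d_m$ be the degree of $\bar m$. Along return
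times $s_i\to\infty$, the $w_{mk}$ and the ratios return to their values at
$0$. So, whenever $b_m>0$,
\[
\theta_ms_i+(d_m-1)\log\big(J_k(s_i)/J_k(0)\big)\to0 .
\]
Because there is a cycle, one of these $m$ has $d_m\ge2$. Hence there is a
$\theta$ with $\theta_m=(d_m-1)\theta$ for all of them, and $P=e^{\theta s}J$
satisfies $P(s_i)\to P(0)$. But $P$ solves the gradient system
\[
P_k'=-P_k\,\partial_{P_k}F(P),\qquad
F(P)=\sum_ma_mb_mP^{\bar m}-\theta\sum_kP_k .
\]
Since $F$ decreases strictly along nonconstant solutions, $P$ is constant. This
proves the claim.

\step{Step 3.} Growth near a constant limit.

For $L\ge1$, let $f_L(s)$ be the logarithm of the largest norm of the propagator
between two times $t'\le t$ in $[e^s,e^{s+L}]$. By \eqref{unit},
$0\le f_L\le CL$. Suppose that the translates by $s_i\to\infty$ converge to a
constant $w$. We show that
\begin{equation}\label{fL}
\limsup_{i\to\infty} f_L(s_i)\le C(w)+n\log(1+L).
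\end{equation}
Let $T=e^{s_i}$. Let $\mathcal S$ be the set of modes with $\alpha_k=\infty$,
and $\mathcal F$ its complement. If $k\in\mathcal S$ and $l\in\mathcal F$ both
occur in $m$, then $w_{ml}=0$, by the sentence preceding \eqref{logw}. So
$\mathsf A_{kl}=o(1/T)$. Starting at any $t'\in[T,e^LT]$, \eqref{l1} gives
\[
\sup|y_{\mathcal S}|+\int\sum_{l\in\mathcal S}\gamma_l^+|y_l|\,dt
\le C|y(t')|+o(1)\sup|y_{\mathcal F}| .
\]
This also bounds the $L^1$ norm of the force of $y_{\mathcal S}$ on
$y_{\mathcal F}$. The block $t\mathsf A_{\mathcal F\mathcal F}$ converges
uniformly to a constant matrix. For positive $I$, this block is the product of
a positive semidefinite matrix and the diagonal matrix $(1/I_l)$. By continuity
the limit has spectrum in $[0,\infty)$, so its propagator over a time at most
$L$ is bounded by $C(w)(1+L)^n$. This gives \eqref{fL}.

\step{Step 4.} Averaging.

We argue as in the semi-uniform ergodic theorem \cite{SS}. Suppose that the
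propagator from some $t_i'\le t_i$ to $t_i$ has norm at least $t_i^\kappa$,
where $t_i\to\infty$. Cut $[0,\log t_i]$ into intervals of length $L$, and
average over the position of the cuts. We get
\[
\kappa\log t_i\le CL+\frac1L\int_0^{\log t_i}f_L(s)\,ds .
\]
Along a subsequence, the distributions of the translates by
$s\in[0,\log t_i]$ converge to a translation invariant probability measure
$\mathbb Q$ on the set of limits. It does not depend on $L$. Let $\bar f_L(w)$
be the upper limit of $f_L(s)$ as $s\to\infty$ and the translates tend to $w$.
Then $\kappa\le\int L^{-1}\bar f_L\,d\mathbb Q$. By Poincar\'e's recurrence
theorem and Step 2, almost every $w$ is constant. By \eqref{fL} and dominated
convergence, the integral tends to $0$ as $L\to\infty$. This is a contradiction.
\myendproof

\section{Comparison of two solutions}

Fix $\kappa=\beta/4$. For $\nu\in\N$, let $B_\nu$ be the set of data considered
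in \S3 for which $|I_\infty|\ge1/\nu$ and the constants in Proposition
\ref{p:decay} and Lemma \ref{l:sens} are at most $\nu$. Every datum of \S3
lies in some $B_\nu$. The constants in \eqref{chi}, \eqref{prop} and Lemma
\ref{l:osc} are uniform on $B_\nu$. For a second solution $\psi'$ we write
$\delta f=f'-f$.

\begin{proposition}\label{p:lip}
For each $\nu$ there are $T_0$ and $C$ such that, if $\psi_0\in B_\nu$ and
$\psi_0'\in B_\nu$ is close enough to it in $H^1$, then
\[
\sum_{k<j}|\delta z_k(T_0)|\le Cd,\qquad
d:=\sum_{k\ge j}|\delta z_k(T_0)|+\norm{P_c\,\delta\eta(T_0)}_{L^2}.
\]
In particular, $B_\nu$ is thin.
\end{proposition}

\myproof
Constants below depend on $\nu$ but not on $T_0$, which will be large. Let
\[
T_1=\sup\Big\{t:\int_{T_0}^ts^{2\kappa}|\delta I|\,ds\le1\Big\}\le\infty .
\]
For $\psi_0'$ close to $\psi_0$ we have $T_1\ge2T_0$. We work on $[T_0,T_1)$,
and on $[T_0,T_1-\tau)$ for expressions containing $\Dt$. Averaging $\delta I$
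over $[T_1/2,T_1]$ shows that $|\delta I_\infty|\les T_1^{-4c}$, with
$\delta I_\infty=0$ if $T_1=\infty$. Hence $|I'-I_\infty|\les t^{-4c}$. With
$\tau$ the period belonging to $\psi$, we thus have
$|\Dt z|+|\Dt z'|\les t^{-2c}$.

To separate the drift of the phases, define
\[
\Lambda_k=\int_{T_0}^t\delta\chi_k\,ds,\qquad
\Lambda=\int_{T_0}^t|\delta I|\,ds\le1,\qquad
\xi_k=e^{-\Lambda_k}z_k'-z_k .
\]
Then $|\Lambda_k|\les\Lambda$, $\xi(T_0)=\delta z(T_0)$ and
\begin{equation}\label{xi.eq}
\dot\xi_k=\chi_k\xi_k+e^{-\Lambda_k}g_k'-g_k .
\end{equation}
For every monomial $\pi$ we have $\pi(z')=e^{\Lambda_\pi}\pi(z)+O(|\xi|)$, where
$\Lambda_\pi$ is a sum of $\Lambda_k$'s and their conjugates. Consequently,
\begin{equation}\label{df}
|\delta f|\les\Lambda R+|\xi|\quad(f\in\mm),\qquad
|\delta f|\les\Lambda(\sigma_k+R)+|\xi|\quad(f\in\mm_k).
\end{equation}
Powers of $\mm$ are handled by the product rule.

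As in \cite{Be}, we measure differences in norms that allow growth in time. Let
$A<\infty$ be the least constant such that, for $T_0\le t<T_1$,
\begin{equation}\label{A}
|\delta I|+\int_{T_0}^t\sum_{l>j}\gamma_l^+|\delta I_l|\,ds\le At^\kappa,\qquad
\norm{\delta v}_{L^2(T_0,t)}\le At^{2\kappa},\qquad |\xi|\le At^{3\kappa}.
\end{equation}
We shall prove that
\begin{equation}\label{goal}
A\les A_1:=d+T_0^{-\kappa}A .
\end{equation}
For large $T_0$ this gives $A\les d$. The estimate of the proposition follows,
and thinness follows from Lemma \ref{l:thin}, with $\Pi$ the $z_0$ plane in the
coordinates $(z,P_c\eta)$.

Put $\bar\e=\e+\e'$ and
\[
E=\norm{\delta v}\loc+\Lambda\bar\e,\qquad
F=(t^{-1/2-2c}+\bar\e)E+|\xi|\bar\e .
\]
Since $\Lambda\le At^{1+\kappa}$, \eqref{d2} gives
\begin{equation}\label{EF}
\norm{\Lambda\bar\e}_{L^2(T_0,t)}\les At^\kappa,\qquad
\norm E_{L^2(T_0,t)}\les At^{2\kappa},\qquad \norm F_{L^1}\les A_1 .
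\end{equation}
Here and below we sum over dyadic intervals and use $4\kappa=\beta\le c$.

\step{Step 1.} The cubic term.

By \eqref{df}, $\delta\mathcal G$ and $P_d\delta\eta$ are
$O(\Lambda R+|\xi|+E)$ in $L^2_3$. Their $L^2(T_0,t)$ norms are
$O(At^{1+\kappa-2c})$. Let
$A_2=\sup_tt^{c-1}\norm{\delta\eta}_{L^2(T_0,t;L^4)}<\infty$. By \eqref{d1},
\[
\norm{\delta N(\eta)}_{L^{4/3}}\les t^{-1-2c}\norm{\delta\eta}_{L^4},\qquad
\norm{\delta N(\eta)}_{L^1}\les t^{-1/2-c}\norm{\delta\eta}_{L^4}.
\]
So $\norm{\delta N(\eta)}_{\mathcal X}\les t^{-1-c}\norm{\delta\eta}_{L^4}$, and
$\norm{\delta N(\eta)}_{L^2\mathcal X}\les T_0^{-2c}A_2$. In the Duhamel formula
for $\delta\eta$, use the Strichartz estimate for the free term, Lemma
\ref{l:D}(b) for $\delta\mathcal G$, and the kernel $t^{-3/4}$ for
$\delta N(\eta)$. This gives
\[
\norm{\delta\eta}_{L^2(T_0,t;L^4)}\les
t^{1/8}d+At^{1+\kappa-2c}\log t+t^{1/4}T_0^{-2c}A_2 .
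\]
Hence $A_2\les d+A$ and $\norm{\delta N(\eta)}_{L^2\mathcal X}\les A_1$.

\step{Step 2.} The remainder $v$.

The size of $\delta\mathcal K$ is $O(t^{-2c}E+|\xi|(\bar\e+t^{-1}))$, which is
$O(A_1)$ in $L^2$. A variation of the energies in the resolvents only raises
their powers, so \eqref{out} still applies. Since $Z=O(|\zeta|^2)$, the
outgoing function $\delta Z(T_0)$ has size $O(T_0^{-2c}|\xi(T_0)|)=O(A_1)$.
Recall that $v=P_c(\eta-Z)$. By \eqref{v.eq}, Step 1, Lemma \ref{l:D}(c) and the
endpoint Strichartz estimate,
\begin{equation}\label{dv}
\delta v=-i\D\,\delta(Wv)+v_*,\qquad\norm{v_*}_{L^2}\les A_1 .
\end{equation}

Consider any expression
$q=\ell(z',(\Lambda_k))v'-\ell(z,0)v=\ell'\,\delta v+(\delta\ell)v$, where
$\ell$ is a smooth family of real linear maps on $L^4\loc$. We have
\[
|\delta\ell|\les\Lambda+|\xi|\les At^{1+\kappa},\qquad
|\Dt\ell'|\les t^{-2c},\qquad |\Dt\delta\ell|\les At^{1+\kappa-2c}.
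\]
For the last bound, write $\delta z_k=(e^{\Lambda_k}-1)z_k+e^{\Lambda_k}\xi_k$
and use $|\Dt\Lambda_k|\les At^\kappa$. Now
\[
\Dt q=\ell'\,\Dt\delta v+(\Dt\ell')\,\delta v(t+\tau)
+(\delta\ell)\,\Dt v+(\Dt\delta\ell)\,v(t+\tau).
\]
By \eqref{A}, \eqref{d3} and \eqref{d2}, the last three terms have
$L^2(T,2T)$ norms at most $CAT^{2\kappa-2c}$, $CAT^{\kappa-\beta}$ and
$CAT^{\kappa-2c}$. Thus
\begin{equation}\label{q}
\begin{aligned}
\norm q_{L^2(T_0,t)}&\le\sup|\ell|\,\norm{\delta v}_{L^2(T_0,t)}+CAt^\kappa,\\
\norm{\Dt q}_{L^2}&\le\sup|\ell|\,\norm{\Dt\delta v}_{L^2}+CA_1 .
\end{aligned}
\end{equation}
Take $\ell=W=O(\e_0)$ in \eqref{dv}. Absorbing the small terms, and using
\eqref{comm} with $t_0=T_0$ for the second bound, we obtain
\begin{equation}\label{dv2}
\norm E_{L^2(T_0,t)}\les d+At^\kappa,\qquad
\norm{\Dt\delta v}_{L^2}\les d+AT_0^\kappa .
\end{equation}
In particular $\norm{\delta v}_{L^2(T_0,t)}\les A_1t^{2\kappa}$.

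\step{Step 3.} The amplitudes.

By \eqref{z.eq} and \eqref{df}, the force in \eqref{xi.eq} is
$O(\sigma_kE+F)$. For $k\ge j$, integrate forward from $T_0$. By \eqref{prop},
\eqref{EF} and \eqref{dv2}, $|\xi_k(t)|\les d+At^\kappa$.

For $k<j$ the force is $\sum\pi(\zeta)q_\pi+O(F)$. The sum is over the principal
monomials, and
\[
q_\pi=e^{\Lambda_\pi-\Lambda_k}\ell_\pi(z')v'-\ell_\pi(z)v .
\]
We integrate backward from $T_1$. If $T_1=\infty$ there is no boundary term.
Otherwise the definition of $T_1$ gives $1\le AT_1^{1+3\kappa}$, and \eqref{d3}
gives $|\xi_k(T_1)|\les T_1^{-1-\beta}\le A$. Lemma \ref{l:osc}, \eqref{q} and
\eqref{dv2} now show that $|\xi_k(t)|\les d+AT_0^\kappa$. In both cases
$|\xi_k|\les A_1t^{3\kappa}$.

\step{Step 4.} The powers $I_k$.

For $k<j$, \eqref{d3} gives $|\delta z_k|\les At^{3\kappa}$ and
$|\delta I_k|\les At^{-1-\kappa}$. So $\delta I_k$ is $O(A_1)$ in both
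$L^\infty$ and $L^1$.

For $k\ge j$, we have $\dot I_k=XI_k+2\Re\bar z_kg_k$. Since
$\bar z_kb_k\in\mm$, the variation of the last term is $O(F)$. We expand
\eqref{rate} to first order at $I$, and sort its terms as in the proof of
\eqref{chi}. Any term of the derivative which contains a lower $I_l$ is
$O(t^{-2})$. Thus $y=(\delta I_k)_{k>j}$ satisfies $\dot y=-\mathsf Ay+f$, where
\[
|f|\les f_1:=t^{-4c}\sum_{l>j}\gamma_l^+|y_l|+t^{-1-4c}|\delta I|
+\sum_{l<j}|\delta I_l|+|\delta I|^2+F .
\]
In the same way, $|\frac d{dt}\delta I_j|\les\sum_{l>j}\gamma_l^+|y_l|+f_1$.
By the definition of $T_1$, $\int|\delta I|^2\le AT_0^{-\kappa}$. The other terms
of $f_1$ are $O(A_1)$ in $L^1$ by \eqref{A} and \eqref{EF}. Lemma \ref{l:sens}
now bounds the first quantity in \eqref{A} by $CA_1t^\kappa$. This proves
\eqref{goal}.
\myendproof

\section{Unstable excited states and vanishing solutions}

\subsection{The case $e_0<2e_j$}

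\begin{proposition}\label{p:unst}
Let $j\ge1$ and $e_0<2e_j$. The small data for which \eqref{asy} holds with this
$j$ and $\rho>0$ lie in countably many thin sets.
\end{proposition}

\myproof
Fix a small $\rho>0$, and let $Q=Q_j(\rho)$ have frequency $E$. The linearized
equation is $i\partial_th=(H_1-E)h+\la Q^2\bar h$, with $H_1=H_0+2\la Q^2$. Its
instability is known \cite{TY2,NPT}; we recall the argument under our
assumptions. The function $h=fe^{-i\nu t}+\bar ge^{i\bar\nu t}$ is a solution if
\[
(H_1-E-\nu)f+\la Q^2g=0,\qquad (H_1-E+\nu)g+\la Q^2f=0 .
\]
Let $\tilde e_0,\tilde\phi_0$ be the ground state energy and ground state of
$H_1$, and let $\nu_0=E-\tilde e_0$. For $|\nu-\nu_0|\le\rho^3$ and
$\Im\nu\ge0$, solve for $f$ and for $g-\tilde\phi_0\perp\tilde\phi_0$ by a
Neumann series in weighted spaces. The remaining equation is
\[
\nu=\nu_0+\rho^4(R_+(2e_j-e_0)G,G)+o(\rho^4),\qquad G=\la\phi_0\phi_j^2 ,
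\]
with a right side that is continuous in $\nu$. The index $2\one_j-\one_0$ is
minimal resonant. By A2 and Brouwer's theorem there is a solution with
$\Im\nu>0$.

By local smoothing, the time one map $\mathcal T$ of the linearized equation on
$L^2$ is a compact perturbation of a unitary map. So there is a spectral
projection $P_u$ of finite real rank at least two, with the following property.
In an equivalent norm, $\mathcal T$ expands the range of $P_u$ by at least
$a_2$, and has norm at most $a_1$ on the kernel, where $1<a_1<a_2$. Also
$P_u(iQ)=0$, since $\mathcal T$ fixes $iQ$.

Take $0<\delta_1\ll\delta_0\ll1$. Let $B$ be the set of small data such that
$\psi(t)$ stays within $\delta_1$ of $\{e^{i\theta}Q\}$ in $L^4$ for $t\ge T$.
For $\psi_0\in B$, choose $\theta_l$ with
$\norm{\psi(T+l)-e^{i\theta_l}Q}_{L^4}\le\delta_1$. Since
$\frac d{dt}(\psi,Q)=-iE(\psi,Q)+O(\delta_1)$, we have
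$\psi(T+l+s)=e^{i\theta_l-iEs}Q+O(\delta_1)$ in $L^4$ for $0\le s\le1$.

Let $\psi_0'\in B$ be close to $\psi_0$, and put
$h_l=e^{-i\theta_l}(\psi'-\psi)(T+l)$. If $\norm{h_l}_{L^2}\le\delta_0$, then on
the next unit interval $\psi'-\psi$ is small in $L^2$, hence in $L^4$. In the
rotating frame it solves a linear equation whose coefficients are close in
$L^\infty_tL^2_x$ to those of the linearized one. By the Strichartz estimates,
$h_{l+1}=\mathcal Th_l+o(1)\norm{h_l}_{L^2}$ as $\delta_0\to0$.

Suppose that $\norm{P_uh_0}>\norm{(1-P_u)h_0}$. This inequality persists, and
$\norm{P_uh_l}$ grows geometrically, until
$\norm{P_uh_l}\sim\norm{h_l}\sim\delta_0$. At that time
$h_l=(e^{i\vartheta}-1)Q+\tilde h$, where $|\vartheta|\les\delta_0$ and
$\tilde h$ is bounded in $L^2$ and $O(\delta_1)$ in $L^4$. As $P_u$ has finite
rank, $\norm{P_uh_l}\le C\delta_0^2+o(1)$ when $\delta_1\to0$. This is a
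contradiction. Hence $\norm{h_0}_{L^2}\les\norm{(1-P_u)h_0}_{L^2}$, and $B$ is
thin by Lemma \ref{l:thin}. Countably many choices of $\rho$ and $T$ cover all
the data in question.
\myendproof

\subsection{The case $\rho=0$}

\begin{proposition}\label{p:van}
The small data in $Y$ for which \eqref{asy} holds with $\rho=0$ lie in countably
many thin sets.
\end{proposition}

\myproof
Here we use the coordinates of \cite{CM3}, and let $R=\sum|z^p|$, summed over
the minimal resonant $p$. The following facts are taken from that paper. There
are a localized finite sum of harmonics $\phi(z)=\sum z_k\phi_k+O(|z|^3)$ and a
vector field $X_k=-i\varpi_k(I)z_k$, with $\varpi$ real and $\varpi(0)=e$, such
that
\[
G:=H_0\phi+N(\phi)-iX\phi=\sum z^pG_p+O(|z|^2R).
\]
Write $\psi=\phi(z)+\eta$ with $\bk{i\eta,D\phi\,y}=0$ for all $y$, and
$\dot z=X+g$. Then $R\in L^2_t$, $\eta\in L^2_tW^{1,6}$, and
\begin{equation}\label{modCM}
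\bk{iD\phi\,g,D\phi\,y}=\bk{G,D\phi\,y}+\bk{\eta,DG\,y}
+O\big(|y|\,\norm\eta\loc(|g|+\norm\eta\loc)\big).
\end{equation}

In our case $z\to0$ and $\norm\eta_{L^4}\to0$. So
$D\phi\,g=-iP_dG+o(1)(R+\norm\eta\loc)$. Put
\[
h=P_c\eta+\sum z^pR_+(p\cdot e)P_cG_p,\qquad \e=\norm h\loc .
\]
Then $\norm\eta\loc\les R+\e$ and
$\frac d{dt}z^p=-i(p\cdot e)z^p+o(1)(R+\e)$. The bound \eqref{S} holds as
before. The equation for $h$ has the source $N(\eta)$ and localized or outgoing
sources of size $o(1)S$. Hence \eqref{crude} also holds.

Taking $y=X$ in \eqref{modCM}, we find
\[
\frac d{dt}\mathcal H[\phi(z)]=\bk{iX\phi+G,\,X\phi+D\phi\,g}
=-\bk{\eta,XG}+o(1)(R+\e)^2 .
\]
Since $G$ has finitely many harmonics, $XG=-i\sum(p\cdot e)z^pG_p+O(|z|^2R)$.
Substitute the definition of $h$. The diagonal terms give
$-\sum(p\cdot e)|z^p|^2\Im(R_+(p\cdot e)G_p,G_p)$. By A1, each cross term is the
time derivative of an $O(R^2)$ function, up to $o(1)(R+\e)^2$. By A2, for large
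$t$,
\[
\frac d{dt}\big(\mathcal H[\phi(z)]+O(R^2)\big)\le-c_1R^2+C\e^2 .
\]
The function in parentheses tends to $0$. It is at most $-c_1|z|^2$, since all
the $e_k$ are negative. Hence
\[
|z(t)|+\norm R_{L^2(t,\infty)}\les\norm\e_{L^2(t,\infty)} .
\]
If the left side is $O(t^{-b})$ with $0\le b<1/2$, then
$\int_0^tR\les t^{1/2-b}$, and \eqref{crude} improves $b$ to $b+1/8$. After
finitely many steps the exponent exceeds $1/2$. So $z\in L^2_t$ and
$\psi\in L^2_tL^\infty_x$.

For $T\in\N$ and a small fixed $\delta_0$, let $B$ be the set of these data with
$\norm\psi_{L^2(T,\infty;L^\infty)}\le\delta_0$. For two such solutions,
Gronwall's inequality gives
$\norm{\delta\psi(t)}_{L^2}\le2\norm{\delta\psi(T)}_{L^2}$ for $t\ge T$. Since
$P_d\delta\psi(t)\to0$,
\[
\norm{P_d\delta\psi(T)}_{L^2}\le\int_T^\infty\norm{\delta N(\psi)}_{L^2}\,dt
\le\tfrac12\norm{\delta\psi(T)}_{L^2}.
\]
Thus $B$ is thin, with $\Pi=\C\phi_0$ at time $T$.
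\myendproof

\subsection{Proof of Theorem \ref{main}}

By Theorem A, every small solution satisfies \eqref{asy}. If $\rho=0$,
Proposition \ref{p:van} applies. If $\rho>0$ and $j\ge1$, then $2e_j\ne e_0$ by
A1, and Proposition \ref{p:lip} or Proposition \ref{p:unst} applies. Lemma
\ref{l:thin} gives the set $\mathcal N$.

Let $\Gamma$ be one of the graphs, and let $\mathbb P$ be quasi-invariant under
a dense subspace. This subspace contains a vector $h$ so close to a unit vector
of $\Pi$ that each line parallel to $h$ meets $\Gamma$ at most once. By Fubini's
theorem, $\int_\R\mathbb P(\Gamma-sh)\,ds=0$. So some translate of $\Gamma$ is
null, and $\mathbb P(\Gamma)=0$. Finally, a Gaussian measure on $Y$ with full
support is quasi-invariant under its Cameron--Martin space, which is dense in
$Y$ and hence in $H^1$.
\myendproof

\begin{thebibliography}{JLSX}
\small

\bibitem[BJ]{BJ} P.~W. Bates and C.~K.~R.~T. Jones, Invariant manifolds for
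semilinear partial differential equations, Dynamics Reported 2 (1989), 1--38.

\bibitem[Be]{Be} M. Beceanu, A critical center-stable manifold for
Schr\"odinger's equation in three dimensions, Comm. Pure Appl. Math. 65 (2012),
431--507.

\bibitem[BP]{BP} V.~S. Buslaev and G.~S. Perelman, On the stability of solitary
waves for nonlinear Schr\"odinger equations, Amer. Math. Soc. Transl. Ser. 2,
164 (1995), 75--98.

\bibitem[C]{C} S. Cuccagna, On instability of excited states of the nonlinear
Schr\"odinger equation, Physica D 238 (2009), 38--54.

\bibitem[CM1]{CM1} S. Cuccagna and M. Maeda, On small energy stabilization in
the NLS with a trapping potential, Anal. PDE 8 (2015), 1289--1349.

\bibitem[CM2]{CM2} S. Cuccagna and M. Maeda, Coordinates at small energy and
refined profiles for the nonlinear Schr\"odinger equation, Ann. PDE 7 (2021);
arXiv:2004.01366.

\bibitem[CM3]{CM3} S. Cuccagna and M. Maeda, A note on small data soliton
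selection for nonlinear Schr\"odinger equations with potential,
arXiv:2107.13878.

\bibitem[GY]{GY} A. Galtbayar and K. Yajima, Resolvent estimates in amalgam
spaces and asymptotic expansions for Schr\"odinger equations, RIMS
K\^oky\^uroku Bessatsu B45 (2014), 113--130.

\bibitem[GNT]{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic
stability and completeness in the energy space for nonlinear Schr\"odinger
equations with small solitary waves, Int. Math. Res. Not. (2004), 3559--3584.

\bibitem[JMP]{JMP} A. Jensen, \'E. Mourre and P. Perry, Multiple commutator
estimates and resolvent smoothness in quantum scattering theory, Ann. Inst.
H. Poincar\'e Phys. Th\'eor. 41 (1984), 207--225.

\bibitem[JLSX]{JLSX} H. Jia, B. Liu, W. Schlag and G. Xu, Generic and
non-generic behavior of solutions to the defocusing energy critical wave
equation with potential in the radial case, arXiv:1506.04763; Global center
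stable manifold for the defocusing energy critical wave equation with
potential, arXiv:1706.09284.

\bibitem[JSS]{JSS} J.-L. Journ\'e, A. Soffer and C.~D. Sogge, Decay estimates
for Schr\"odinger operators, Comm. Pure Appl. Math. 44 (1991), 573--604.

\bibitem[KT]{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J.
Math. 120 (1998), 955--980.

\bibitem[LLY]{LLY} Z. Lei, J. Liu and Z. Yang, Energy transfer and radiation in
Hamiltonian nonlinear Klein--Gordon equations: general case, arXiv:2307.16191.

\bibitem[NPT]{NPT} K. Nakanishi, T.~V. Phan and T.-P. Tsai, Small solutions of
nonlinear Schr\"odinger equations near first excited states, J. Funct. Anal.
263 (2012), 703--781.

\bibitem[SW1]{SW1} A. Soffer and M.~I. Weinstein, Resonances, radiation damping
and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136
(1999), 9--74.

\bibitem[SW2]{SW2} A. Soffer and M.~I. Weinstein, Selection of the ground state
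for nonlinear Schr\"odinger equations, Rev. Math. Phys. 16 (2004), 977--1071.

\bibitem[SS]{SS} R. Sturman and J. Stark, Semi-uniform ergodic theorems and
applications to forced systems, Nonlinearity 13 (2000), 113--143.

\bibitem[T]{T} T.-P. Tsai, Asymptotic dynamics of nonlinear Schr\"odinger
equations with many bound states, J. Differential Equations 192 (2003),
225--282.

\bibitem[TY1]{TY1} T.-P. Tsai and H.-T. Yau, Relaxation of excited states in
nonlinear Schr\"odinger equations, Int. Math. Res. Not. (2002), 1629--1673;
arXiv:math-ph/0110009.

\bibitem[TY2]{TY2} T.-P. Tsai and H.-T. Yau, Stable directions for excited
states of nonlinear Schr\"odinger equations, Comm. Partial Differential
Equations 27 (2002), 2363--2402.

\bibitem[TY3]{TY3} T.-P. Tsai and H.-T. Yau, Classification of asymptotic
profiles for nonlinear Schr\"odinger equations with small initial data, Adv.
Theor. Math. Phys. 6 (2002), 107--139.

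\end{thebibliography}
\end{document}
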